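\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem*{hexthm}{Hexagonal Packing Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Imm}{Imm}

\title{Circle packings, limit shapes and Doyle's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

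\begin{document}

\begin{abstract}
We prove Doyle's conjecture: every locally univalent circle packing in the plane with hexagonal nerve is the regular packing or a Doyle spiral. More generally, we determine the doubly periodic nerves, of circle packings and of Delaunay circle patterns, all of whose immersions are Doyle spirals. They are exactly the nerves for which the limit shape of large balls is not a parallelogram. No bound on the radii or on their ratios is assumed.
\end{abstract}

\maketitle

\section{Introduction}
Let $\T$ be a triangulation of the plane. An \emph{immersed} (or \emph{locally univalent}) \emph{circle packing} with nerve $\T$ is a family of round disks $D_v\subseteq\C$, one for each vertex, such that the three disks of every face are mutually externally tangent and positively oriented, and the neighbors of every disk wind around it exactly once. The packing is \emph{embedded} if the disks have disjoint interiors.

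Up to similarity, an immersed packing is determined by its radii $r_v$. Positive numbers $r_v$ arise in this way if and only if the Euclidean triangles with side lengths $r_v+r_w$ have angle sum $2\pi$ at every vertex. We write $\Imm(\T)$ for the set of such radii up to a common factor.

The basic example of a nerve is the \emph{hexagonal} triangulation, in which every vertex has degree six. Its embedded packings were determined by Rodin and Sullivan \cite{RS87}.

\begin{hexthm}
In an embedded circle packing with hexagonal nerve, all disks have the same radius.
\end{hexthm}

Luo and Zhang \cite[Question 1.1]{LZ23} ask for the deformation space of the circle packings with a given infinite nerve. They find it for embedded packings whose nerve is generated by a finite subdivision rule. In this paper we study the same problem for immersed packings.

\begin{question}\label{q:m}
Given a doubly periodic triangulation $\T$, what is $\Imm(\T)$?
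\end{question}

Embedded packings are discrete analogues of injective entire functions, and these are affine. Immersed packings are analogues of entire functions without critical points, and these form the infinite-dimensional family $\int e^{g(z)}dz$. Doyle found hexagonal packings that imitate the exponential function, and he conjectured that there are no further examples (see \cite{BDS94, Sch97, BH01}). On the other hand, Schramm \cite{Sch97} found a circle pattern with the combinatorics of the square grid that imitates the error function. We prove Doyle's conjecture, and we identify the invariant of the nerve that separates these two behaviors.

\subsection{Doyle spirals}
Label the vertices of the hexagonal triangulation by the points $m+ne^{\pi i/3}$ with $m,n\in\Z$. For any $A,B>0$, the radii $r_{m,n}=A^mB^n$ define an immersed packing, called a \emph{Doyle spiral}. We count the regular packing, $A=B=1$, as one of them.

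\begin{theoremx}[Doyle's conjecture]\label{thm:A}
Every immersed circle packing with hexagonal nerve is a Doyle spiral.
\end{theoremx}

\subsection{Periodic triangulations and their limit shapes}
Let $\T$ be a triangulation of $\R^2$ that is invariant under a lattice $\Lambda\cong\Z^2$ of translations. We call an immersed packing with nerve $\T$ a \emph{Doyle spiral} if there is a homomorphism $N:\Lambda\to\R$, its \emph{slope}, with $r_{v+t}=e^{N(t)}r_v$ for all $v$ and all $t\in\Lambda$.

The balls of radius $n$ in the graph metric of $\T$, rescaled by $1/n$, converge to a centrally symmetric convex polygon. We call it the \emph{limit shape} of $\T$.

\begin{theoremx}\label{thm:B}
Let $\T$ be a doubly periodic triangulation of the plane.
\begin{enumerate}[label=(\roman*)]
\item If the limit shape is not a parallelogram, then every immersed circle packing with nerve $\T$ is a Doyle spiral, and the slope gives a bijection $\Imm(\T)\to\R^2$.
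\item If the limit shape is a parallelogram, then there is an immersed circle packing with nerve $\T$ that is not a Doyle spiral.
\end{enumerate}
\end{theoremx}

\begin{remark}
The limit shape is computed from the finitely many simple cycles of $\T/\Lambda$ (see \S\ref{ss:norm}). For the hexagonal triangulation it is a hexagon. More generally, case (i) holds whenever $\T$ has a rotational symmetry of order three. Case (ii) holds for the square grid with a vertex added in each square and joined to its four corners.
\end{remark}

\subsection{Circle patterns}\label{ss:patterns}
Theorem~\ref{thm:B} is a special case of a result on Delaunay circle patterns. Let $\G$ be a $\Lambda$-invariant decomposition of $\R^2$ into topological polygons, with all vertices of degree at least three. Let $\theta$ be a $\Lambda$-invariant function from the edges to $(0,\pi)$ whose sum around every face is $2\pi$. The vertices stand for circles, the faces for points where circles meet, and $\theta$ for the angles between radii at those points.

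Given radii $r_v$ and an edge $vw$, form the triangle in which sides of lengths $r_v$ and $r_w$ enclose the angle $\theta_{vw}$. Let $\alpha_{vw}$ be its angle opposite the side $r_w$, that is, its angle at the center of the circle $v$. The radii define an \emph{immersed circle pattern} if
\begin{equation}\label{eq:pattern}
\sum_{w\sim v}\alpha_{vw}=\pi\qquad\text{for every vertex }v
\end{equation}
(see \cite{BS04}). We assume that \eqref{eq:pattern} has a $\Lambda$-invariant solution, so that $(\G,\theta)$ comes from a doubly periodic pattern. Doyle spirals are defined as before. So is the limit shape, with each edge given the length $\theta$.

\begin{theoremx}\label{thm:C}
Let $(\G,\theta)$ come from a doubly periodic circle pattern. Up to similarity there is exactly one Doyle spiral of each slope. These are the only immersed circle patterns for $(\G,\theta)$ if and only if the limit shape is not a parallelogram.
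\end{theoremx}

All circles in this paper bound disks in $\C$. We do not treat immersions in which a disk may contain $\infty$, and we do not classify the immersions in the parallelogram case.

\subsection{Discussion on related work}
\subsubsection{Embedded packings}
Schramm \cite{Sch91} extended the Hexagonal Packing Theorem to all embedded packings whose nerve is a triangulation and whose carrier is the plane. He \cite{He99} proved rigidity for disk patterns, using the fact that the logarithm of the ratio of two systems of radii is harmonic on a recurrent network. Luo and Zhang \cite{LZ23} prove rigidity by iterating skinning maps. These arguments rely on embeddedness, and Doyle spirals show that uniqueness fails without it.

\subsubsection{Immersed packings}
Doyle spirals were studied in \cite{BDS94}. Their counterparts for other periodic nerves are circle patterns on affine tori, and the first assertion of Theorem~\ref{thm:C} is essentially known (see \cite{Lam21}). Callahan and Rodin \cite{CR93} studied the value distribution of hexagonal immersions. Bobenko and Hoffmann \cite{BH01} constructed a larger explicit family of hexagonal packings, which yields no new immersions of the whole nerve. To our knowledge, the closest earlier result is that of Hua and Zhou \cite{HZ24}. They proved Theorem~\ref{thm:A} under the assumption that the ratios of adjacent radii are uniformly bounded.

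\subsection{Methods and outline}
In \S\ref{sec:net} we write \eqref{eq:pattern} as a conservation law for $u=\log r$ with bounded flux. Like the minimal surface equation, it has a conjugate function $\psi$ that is Lipschitz however fast $u$ grows. Here $\psi$ is $1$-Lipschitz for a periodic metric, whose large balls have the limit shape of the nerve. Where the gradient of $u$ is very large, $\psi$ increases at almost full speed along geodesics. This idea comes from the theory of Jenkins and Serrin \cite{JS66}.

Rigidity is proved in \S\ref{sec:rigid}. As in \cite{HZ24}, we consider the harmonic functions $u(\cdot+t)-u$. These may be unbounded, but their conjugates $\psi(\cdot+t)-\psi$ are bounded. We apply a length-area argument, modeled on the Gross star theorem (see \cite{Nev70}), to their level curves. If $u$ is not a Doyle spiral, it shows that $\psi$ looks like $\pm\|z\|$ on every line through two opposite corners of the limit shape. The Lipschitz condition allows different signs at adjacent corners only for a parallelogram, and equal signs contradict the maximum principle.

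In \S\ref{sec:flex} we treat parallelograms. We build an approximate solution with alternating signs and correct it by minimizing a convex functional, of the type used for finite patterns in \cite{CdV91, Riv94, BS04}.

\section{Periodic networks and limit shapes}\label{sec:net}
In this section, we state a theorem on nonlinear networks (Theorem~\ref{thm:net}) and deduce Theorems~\ref{thm:A}, \ref{thm:B} and \ref{thm:C} from it. The letters $C$ and $\kappa$ denote positive constants that may change from line to line.

\subsection{Networks}
Let $\G$ be as in \S\ref{ss:patterns}, and let $\G^*$ be the dual decomposition, drawn $\Lambda$-invariantly. We write $v,w$ for vertices of $\G$ and $a,b$ for vertices of $\G^*$. Unless stated otherwise, an \emph{edge} is an oriented edge $e$ of $\G^*$. It runs from $e^-$ to $e^+$, its reverse is $\bar e$, and the vertices of $\G$ to its left and right are $e^L$ and $e^R$. For functions $u$ on the vertices of $\G$ and $\psi$ on the vertices of $\G^*$, put
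$$
\nabla u(e)=u(e^L)-u(e^R),\qquad d\psi(e)=\psi(e^+)-\psi(e^-).
$$
A function $J$ on edges with $J(\bar e)=-J(e)$ is \emph{closed} if its sum around every face of $\G^*$ vanishes. Equivalently, $J=d\psi$ for some $\psi$. \emph{Periodic} means $\Lambda$-invariant.

\begin{defn}
A \emph{network} is a periodic family of $C^1$ functions $F_e:\R\to\R$ with
$$
F_e(0)=0,\qquad F_{\bar e}(-\zeta)=-F_e(\zeta),\qquad 0<F_e'(\zeta)\le C\exp(-|\zeta|).
$$
A function $u$ is a \emph{solution} if there is a function $\psi$, its \emph{conjugate}, with
$$
d\psi(e)=F_e(\nabla u(e))\qquad\text{for all }e.
$$
It is a \emph{Doyle solution} of slope $N$ if $N$ is linear and $u-N$ is periodic.
\end{defn}

\begin{lem}\label{lem:doyle}
Up to an additive constant, there is a unique Doyle solution of each slope.
\end{lem}
\begin{proof}
Consider the functions $u$ with $u-N$ periodic, modulo constants. The solutions among them are the critical points of $\sum_{e \bmod\Lambda}\int_0^{\nabla u(e)}F_e$. This functional is strictly convex and proper.
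\end{proof}

Give $e$ the length $\lambda(e)=F_e(+\infty)>0$, which may differ from $\lambda(\bar e)$. Let $\dist(a,b)$ be the least length of a directed path from $a$ to $b$. We call $\psi$ \emph{admissible} if $d\psi\le\lambda$ on all edges, or equivalently if $\psi(b)-\psi(a)\le\dist(a,b)$ for all $a,b$. An edge is \emph{tight} for $\psi$ if $d\psi(e)=\lambda(e)$. For admissible $\psi$, a directed path of tight edges is a geodesic, and it cannot be closed. The conjugate of a solution is admissible and has no tight edges.

\subsection{The stable norm}\label{ss:norm}
A \emph{cycle} is a closed directed walk $\gamma$ in $\G^*/\Lambda$. It has a homology class $[\gamma]\in\Lambda$. A \emph{circulation} is a nonnegative linear combination of cycles. For $z\in\R^2$, let $\|z\|$ be the least length of a circulation of class $z$.

Every circulation decomposes into simple cycles. So the unit ball $\B$ of $\|\cdot\|$ is a convex polygon, namely the convex hull of the points $[\gamma]/\lambda(\gamma)$ with $\gamma$ simple. A cycle is \emph{minimal} if $\lambda(\gamma)=\|[\gamma]\|$. A \emph{corner class} is a primitive vector of $\Lambda$ pointing to a vertex of $\B$. An essential simple curve on a torus has primitive class, so every corner class is the class of a simple minimal cycle.

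Let $S$ be a vertex or a side of $\B$. Choose a linear function $p_S\le\|\cdot\|$ with equality exactly on the cone over $S$. Let $\M_S$ be the set of edges whose projection lies on a minimal cycle with class in this cone. An edge is \emph{$S$-free} if neither it nor its reverse belongs to $\M_S$. If $S$ is the vertex given by a corner class $t$, we write $t$ in place of $S$. The next lemma collects standard facts on periodic metrics (cf.\ \cite{Bur92, KS06}).

\begin{lem}\label{lem:norm}
The following hold.
\begin{enumerate}
\item There is an admissible function $\Psi_S$, with $\Psi_S-p_S$ periodic, whose set of tight edges is $\M_S$. Every cycle contained in $\M_S/\Lambda$ is minimal, with nonzero class in the cone over $S$.
\item If $t$ is a corner class, then every connected component of $\M_t$ lies in a strip parallel to $t$ of uniformly bounded width.
\item There is a constant $C_0$ with $\big|\dist(a,b)-\|b-a\|\big|\le C_0$ for all $a,b$.
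\end{enumerate}
\end{lem}
\begin{proof}
(1) Give each edge of $\G^*/\Lambda$ the weight $\lambda(e)-p_S(e^+-e^-)$. Cycles have nonnegative weight, and $\M_S/\Lambda$ is the union of the cycles of weight zero. Decrease the weights of all other edges slightly, so that no simple cycle becomes negative. Let $\pi(a)$ be the least weight of a walk from a base vertex to $a$. Then $\Psi_S=p_S+\pi$ is admissible and has no tight edges outside $\M_S$. Summing over cycles of weight zero shows that it is tight on $\M_S$. Consequently every circulation $\gamma$ supported on $\M_S/\Lambda$ satisfies $\lambda(\gamma)=p_S([\gamma])$, which gives the second assertion.

(2) A component of $\M_t/\Lambda$ carries a circulation $\gamma$ that is positive on all its edges. Let $\beta$ be a closed walk in this component that may disregard orientations. For small $\epsilon$, the chain $\gamma+\epsilon\beta$ is again a circulation supported on $\M_t/\Lambda$. Both circulations have class in $\R t$, so $[\beta]\in\R t$. The claim follows.

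(3) The functions $\Psi_S$ for the sides $S$ give the lower bound on $\dist$. For the upper bound, write $b-a=nt+n't'+O(1)$, where $t,t'$ are the corner classes of one side and $n,n'\ge0$ are integers. Then follow minimal cycles of these two classes.
\end{proof}

By (1), every simple cycle in $\M_t/\Lambda$ has class exactly $t$. Every edge of $\M_t/\Lambda$ lies on such a cycle. By (3), $\B$ is the limit shape of the balls of $\dist$.

\begin{theorem}\label{thm:net}
Suppose that $\B=-\B$. Then every solution is a Doyle solution if and only if $\B$ is not a parallelogram.
\end{theorem}

\subsection{Circle patterns as networks}
Let $(\G,\theta)$ be as in Theorem~\ref{thm:C}, with periodic radii $r^0$ and angles $\alpha^0$. Put $u=\log(r/r^0)$. For an edge $e$ with $e^R=v$ and $e^L=w$, define $F_e$ by
$$
F_e(\nabla u(e))=\alpha_{vw}-\alpha^0_{vw}.
$$
We have $\alpha_{vw}+\alpha_{wv}=\pi-\theta_{vw}$. The derivative of $\alpha_{vw}$ with respect to $\xi=\log(r_w/r_v)$ is
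$$
\frac{\sin\theta_{vw}}{2(\cosh\xi-\cos\theta_{vw})}.
$$
So the $F_e$ form a network. Equation \eqref{eq:pattern} says that $F(\nabla u)$ is closed. Thus immersed patterns correspond to solutions, and Doyle spirals to Doyle solutions. The length of $e$ is $\lambda(e)=\alpha^0_{wv}$, the angle at the center of the circle on its left.

\begin{lem}\label{lem:shape}
The polygon $\B$ is twice the limit shape of $(\G,\theta)$. In particular $\B=-\B$.
\end{lem}
\begin{proof}
The discussion in \S\ref{ss:norm} also applies to $\G$ with the lengths $\theta$. So it suffices to match each simple essential cycle of either graph with a homologous cycle of the other, in such a way that the $\theta$-length is twice the $\lambda$-length. We use the fact that a simple essential $n$-gon on a flat torus has angle sum $n\pi$ on each of its two sides.

Reflecting the triangle of each edge of $\G/\Lambda$ in the line of centers gives a kite, and these kites glue to a flat torus. Let $\gamma=(v_1,\dots,v_n)$ be a simple essential cycle of $\G/\Lambda$, drawn along the lines of centers. Its angle at $v_i$ on the right is
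$$
\alpha^0_{v_iv_{i-1}}+\alpha^0_{v_iv_{i+1}}+2\sum_w\alpha^0_{v_iw},
$$
where the sum runs over the edges $v_iw$ that leave $\gamma$ to the right. The duals of these edges form a cycle $\gamma^*$ homologous to $\gamma$, with the $v_i$ on its left. Summing over $i$ gives $n\pi=n\pi-\theta(\gamma)+2\lambda(\gamma^*)$.

Conversely, the polygons inscribed in the circles, with central angles $2\alpha^0_{vw}$, glue to a flat torus whose $1$-skeleton is $\G^*/\Lambda$. Let $\gamma^*$ be a simple essential cycle in it. At the vertex between consecutive edges $e,e'$, let $w_0,\dots,w_k$ be the polygons on its left. The angle on the left is
$$
\pi-\lambda(e)-\lambda(e')+\sum_{i=1}^k\theta_{w_{i-1}w_i}.
$$
The paths $w_0\cdots w_k$ join up to a homologous cycle $\gamma$ of $\G/\Lambda$. Summing again gives $\theta(\gamma)=2\lambda(\gamma^*)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:A}, \ref{thm:B} and \ref{thm:C} from Theorem~\ref{thm:net}]
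Theorem~\ref{thm:C} follows from Theorem~\ref{thm:net} together with Lemmas~\ref{lem:doyle} and \ref{lem:shape}.

Given $\T$, let $\G$ be the incidence graph of its vertices and faces, with $\theta\equiv\pi/2$. At a face of $\T$, equation \eqref{eq:pattern} says that the radius assigned to the face is the inradius of the triangle with sides $r_v+r_w$. At a vertex of $\T$, it then says that the angle sum is $2\pi$. So immersed packings for $\T$ correspond to immersed patterns for $(\G,\theta)$.

By the Koebe--Andreev--Thurston theorem for tori (see \cite{Ste05}), a triangulated torus carries radii with all angle sums $2\pi$, unique up to scale. We apply this to a simplicial finite cover of $\T/\Lambda$. By uniqueness, the resulting radii are $\Lambda$-invariant. The $\theta$-distance between two vertices of $\T$ is $\pi$ times their graph distance. This proves Theorem~\ref{thm:B}.

The limit shape of the hexagonal triangulation is a hexagon, so Theorem~\ref{thm:A} follows.
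\end{proof}

\section{Rigidity of entire solutions}\label{sec:rigid}
In this section, we assume that $\B=-\B$ is not a parallelogram, so that it has at least six sides. Our goal is the following half of Theorem~\ref{thm:net}.

\begin{theorem}\label{thm:rigid}
Every solution is a Doyle solution.
\end{theorem}

In \S\ref{ss:tight} we prove two lemmas on geodesics. In \S\ref{ss:steep} we use them to describe a solution where its gradient is large. The length-area argument is in \S\ref{ss:level}, and the proof is completed in \S\ref{ss:end}.

\subsection{Tight paths}\label{ss:tight}
For a set $A$ of vertices of $\G$, let $\partial A$ be the set of edges with $e^L\in A$ and $e^R\notin A$.

\begin{lem}\label{lem:one}
Let $\psi$ be admissible. If $\partial A$ is nonempty and all its edges are tight, then $\partial A$ is a single bi-infinite directed path.
\end{lem}
\begin{proof}
Take the union of the closed faces of $\G^*$ that correspond to $A$, and remove a small open disk around each vertex on its frontier. The boundary of the resulting region is a properly embedded $1$-manifold, which we orient so that the region is on its left. Its components follow directed paths that partition $\partial A$. These paths are tight, so none is closed. Hence the components are lines.

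Suppose there is more than one. Then two of them, $L$ and $L'$, are joined by an arc whose interior meets no component. This arc leaves $L$ and $L'$ on the same side, say the left. It follows that the right side of $L$ is disjoint from the right side of $L'$.

Let $a$ run along the forward end of either line, and $b$ along the backward end of either line. By tightness and Lemma~\ref{lem:norm}(3), we have $\psi(a)=\|a\|+O(1)$ and $\psi(b)=-\|b\|+O(1)$. Since $\psi$ is admissible,
$$
\|a-b\|\ge\|a\|+\|b\|-O(1).
$$
Choose a side $S$ with $p_S(a-b)=\|a-b\|$. Then $p_S(a)\ge\|a\|-O(1)$ and $p_S(-b)\ge\|b\|-O(1)$. Let $D^+$ be the set of accumulation points of $a/\|a\|$, and $D^-$ that of $-b/\|b\|$. We have shown that every point of $D^+$ shares a side of $\B$ with every point of $D^-$.

Both sets are nonempty. So the closed set $D=D^+\cup D^-$ lies in an arc of three consecutive sides, and any two points of $D$ lie in the union of two adjacent sides. As $\B$ has at least six sides, this arc subtends an angle at most $\pi$, and $D$ cannot contain both of its endpoints. Hence some linear function $f$ is positive on $D$.

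Along both $L$ and $L'$, the function $f$ therefore runs from $-\infty$ to $+\infty$. So one end of the line $\{f=0\}$ lies to the left of both, and its other end lies to the right of both. This is a contradiction.
\end{proof}

\begin{lem}\label{lem:ray}
Let $t$ be a corner class. If an infinite geodesic ray starts at $a$ and passes through $a+t$, then $\dist(a,a+t)=\|t\|$.
\end{lem}
\begin{proof}
We always have $\dist(a,a+t)\ge\|t\|$. For a vertex $b$ on the ray beyond $a+t$,
\begin{equation}\label{eq:ray}
\dist(a,a+t)=\dist(a,b)-\dist(a+t,b)=\dist(a,b)-\dist(a,b-t).
\end{equation}
If some such $b$ is an endpoint of an edge of $\M_t$, then $\dist(b-t,b)=\|t\|$, and we are done.

Suppose there is no such $b$. The lifts of a simple minimal cycle of class $t$ cut the plane into strips. The ray eventually stays in one of them, so it goes to infinity in the direction $\sigma t$ for some sign $\sigma$. By Lemma~\ref{lem:norm}(3), the partial sums of $\lambda-d\Psi_{\sigma t}$ along the ray are bounded. So all but finitely many of its edges lie in $\M_{\sigma t}$, and our assumption gives $\sigma=-1$. Some subpath far along the ray projects to a simple cycle in $\M_{-t}/\Lambda$. Thus the ray visits a vertex $b$ and later visits $b-t$. This makes the right side of \eqref{eq:ray} negative, a contradiction.
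\end{proof}

\subsection{Steep edges}\label{ss:steep}
Fix a corner class $t$. For a solution $u$ with conjugate $\psi$, put
$$
h_t=u(\cdot+t)-u,\qquad \omega_t=\psi(\cdot+t)-\psi.
$$
The function $\omega_t$ is bounded, because $\psi$ is admissible. We call an edge \emph{$M$-steep} if
$$
\min\{u(e^L),u(e^L+t)\}-\max\{u(e^R),u(e^R+t)\}\ge M.
$$

\begin{prop}\label{prop:steep}
For every $\epsilon>0$ there is an $M$ with the following property. If $e$ is $M$-steep for some solution, then there is a sign $\sigma$ such that
$$
e\in\M_{\sigma t},\qquad \big|\omega_t(e^-)-\sigma\|t\|\big|\le\epsilon,\qquad |d\psi(e)-d\Psi_{\sigma t}(e)|\le\epsilon.
$$
\end{prop}
\begin{proof}
Suppose not. After translating and passing to a subsequence, we obtain solutions $u_n$ and one edge $e$ that is $n$-steep for $u_n$ and violates the conclusion. We can choose a number $\ell_n$ between the minimum and the maximum in the definition of steepness so that $|u_n(v)-\ell_n|\to\infty$ for every $v$. Indeed, an interval of length $n$ contains a point at distance at least $\sqrt n/4$ from any given $\lfloor\sqrt n\rfloor$ numbers.

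Pass to a subsequence so that $u_n(v)-\ell_n$ tends to $+\infty$ on a set $A$ and to $-\infty$ off $A$, and so that $\psi_n-\psi_n(e^-)$ converges pointwise to an admissible function $\psi$. All edges of $\partial A$ are tight for $\psi$, and $\partial A$ contains $e$ and $e+t$. By Lemma~\ref{lem:one}, these two edges lie on one bi-infinite tight path.

Suppose $e$ comes first. By Lemma~\ref{lem:ray}, the subpath from $e^-$ to $e^-+t$ has length $\|t\|$. So it projects to a minimal cycle of class $t$. Hence $e\in\M_t$, $\psi(e^-+t)-\psi(e^-)=\|t\|$, and $d\psi(e)=\lambda(e)=d\Psi_t(e)$. The conclusion therefore holds for large $n$, with $\sigma=1$. If $e+t$ comes first, it holds with $\sigma=-1$. Either case is a contradiction.
\end{proof}

\subsection{Level curves}\label{ss:level}
Fix a solution $u$. Its conjugate $\psi$ is Lipschitz, and we extend it to a Lipschitz function on $\R^2$. Choose $R_k\to\infty$ so that $\psi(R_kz)/R_k$ converges locally uniformly to a function $\phi$. Then
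\begin{equation}\label{eq:lip}
\phi(0)=0,\qquad |\phi(z)-\phi(z')|\le\|z-z'\|.
\end{equation}

\begin{prop}\label{prop:level}
Let $t$ be a corner class for which $h_t$ is not constant, and put $\hat t=t/\|t\|$. Then $\nabla u$ is unbounded, and
$$
\phi(\hat t)=\phi(-\hat t)\in\{1,-1\}.
$$
\end{prop}
\begin{proof}
Write $h=h_t$ and $\omega=\omega_t$. We have
\begin{equation}\label{eq:CR}
\nabla h(e)=\nabla u(e+t)-\nabla u(e),\qquad d\omega(e)=F_e(\nabla u(e+t))-F_e(\nabla u(e)).
\end{equation}
In particular, $\nabla h$ and $d\omega$ have the same sign.

\emph{Step 1: a family of level curves.}
Choose an edge $e_0$ with $\nabla h(e_0)>0$, and an open interval $I\subseteq(h(e_0^R),h(e_0^L))$ of length at most $1$. For $c\in I$ that is not a value of $h$, consider the set of edges $\partial\{h>c\}$. It contains $e_0$, it has as many incoming as outgoing edges at each vertex, and $\omega$ increases strictly along its edges. So $e_0$ extends to a bi-infinite directed path $\gamma_c$ in this set, without repeated vertices. We always take the first available edge in a fixed enumeration, which makes $\gamma_c$ measurable in $c$.

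Let $m(e)$ be the measure of $\{c\in I:e\in\gamma_c\}$. If $m(e)>0$, then $m(e)\le\min\{\nabla h(e),1\}$. Moreover,
\begin{equation}\label{eq:area}
\sum_e m(e)\,d\omega(e)=\int_I\sum_{e\in\gamma_c}d\omega(e)\,dc\le2\sup|\omega|<\infty.
\end{equation}

\emph{Step 2: the length-area estimate.}
Call $e$ \emph{$M$-good} if $\nabla u(e)$ and $\nabla u(e+t)$ are both greater than $M$ or both less than $-M$. Otherwise call it \emph{$M$-bad}. For a bad edge, the interval between these two numbers meets $[-M,M]$. The derivatives $F_e'$ have a positive lower bound $\kappa_M$ on $[-M-1,M+1]$. So \eqref{eq:CR} gives $d\omega(e)\ge\kappa_M m(e)$ for every bad edge with $m(e)>0$. By \eqref{eq:area},
$$
\sum_{e\ M\text{-bad}}m(e)^2<\infty.
$$

Let $n_M(c,R)$ be the number of $M$-bad edges of $\gamma_c$ in $2R\B$. This region contains $O(R^2)$ edges. Applying the Cauchy--Schwarz inequality outside a large finite set of edges, we get
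$$
\int_I n_M(c,R)\,dc=\sum_{e\ M\text{-bad},\ e\subseteq2R\B}m(e)=o(R).
$$
Pass to a subsequence of $R_k$, by a diagonal argument over $M\in\mathbb N$. We can then fix $c$ so that $n_M(c,R_k)=o(R_k)$ for every $M$. Put $\gamma=\gamma_c$.

Each half of $\gamma$ has at least $\kappa R_k$ edges in $2R_k\B$. So each half contains infinitely many $M$-good edges, for every $M$. In particular $\nabla u$ is unbounded.

\emph{Step 3: the two ends of $\gamma$.}
An edge $e$ of $\gamma$ satisfies $h(e^R)<c<h(e^L)$. Hence, if $e$ is $M$-good, then $e$ or $\bar e$ is $(M-2|c|)$-steep. The function $\omega$ is bounded and strictly increasing along $\gamma$, so it has different limits at the two ends. By Proposition~\ref{prop:steep}, both limits belong to $\{\pm\|t\|\}$. Thus $\omega\to\|t\|$ at the forward end, and $\omega\to-\|t\|$ at the backward end.

Fix $0<\epsilon<\min\{1,\|t\|\}$, and let $\gamma^+$ be a forward tail of $\gamma$ on which $\omega>0$. Fix $M$ so that Proposition~\ref{prop:steep} applies to the $M$-good edges of $\gamma$. On $\gamma^+$ the sign $\sigma$ must be $1$. So each good edge of $\gamma^+$ lies in $\M_t$ up to orientation, and the Lipschitz function
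$$
f=\psi-\Psi_t
$$
changes by at most $\epsilon$ along it.

Follow $\gamma^+$ until it first leaves $R_k\B$, at a vertex $b_k$. Let $y$ be a nonzero linear function with $y(t)=0$. By Lemma~\ref{lem:norm}(2), $y$ changes by $O(1)$ along each run of good edges. There are only $o(R_k)$ bad edges before $b_k$, so $y=o(R_k)$ on this whole part of the path. After passing to a subsequence, $b_k/R_k$ converges to a point $z\in\{\hat t,-\hat t\}$.

\emph{Step 4: the value of $\phi$ at $z$.}
The path may go back and forth many times, so we estimate $f$ at first passages. Let $x=\pm p_t$, with the sign chosen so that $x(z)=1$. Let $a_0$ be the initial vertex of $\gamma^+$, and let $a_j$ be its first vertex with $x\ge x(a_0)+j/\epsilon$. At most $\epsilon R_k+O(1)$ of these vertices precede $b_k$, and the last of them is within $o(R_k)$ of $b_k$. Let $\nu_j$ be the number of bad edges between $a_j$ and $a_{j+1}$. The constants in the next paragraph do not depend on $\epsilon$.

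If $\nu_j\ge1$, then $\|a_{j+1}-a_j\|\le C\nu_j/\epsilon$. These indices contribute $o(R_k)$ to the total change of $f$. If $\nu_j=0$, the path from $a_j$ to $a_{j+1}$ lies in a strip of bounded width. Consider the part of it after its last vertex with $x\le x(a_j)$. This part starts within distance $C$ of $a_j$. It has at most $C/\epsilon$ edges, because it repeats no vertex and $x$ varies on it by at most $C/\epsilon$. So $|f(a_{j+1})-f(a_j)|\le C$.

Summing over $j$ gives $|f(b_k)|\le C\epsilon R_k+o(R_k)$. Hence $|\phi(z)-p_t(z)|\le C\epsilon$. Since $\epsilon$ is arbitrary,
$$
\phi(\hat t)=1\quad\text{or}\quad\phi(-\hat t)=-1.
$$
The same argument on a backward tail, with $\M_{-t}$ and $\Psi_{-t}$, gives
$$
\phi(-\hat t)=1\quad\text{or}\quad\phi(\hat t)=-1.
$$
These two statements together prove the proposition.
\end{proof}

\subsection{Proof of rigidity}\label{ss:end}
\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
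We consider two cases.

Case (1): $h_t$ is constant for some corner class $t$. Then $\omega_t$ is constant, by \eqref{eq:CR}. Summing the strict inequality $d\psi<\lambda$ along minimal cycles of classes $t$ and $-t$ gives $|\omega_t|<\|t\|$. If $\nabla u$ were unbounded, there would be arbitrarily steep edges, and Proposition~\ref{prop:steep} would give $|\omega_t|=\|t\|$. So $\nabla u$ is bounded.

By Proposition~\ref{prop:level}, $h_{t'}$ is then constant for every corner class $t'$. The corner classes generate a subgroup of finite index in $\Lambda$. For any $s\in\Lambda$, the function $h_s=u(\cdot+s)-u$ is invariant under this subgroup, so it attains its maximum at some vertex $v$. The edges with $e^L=v$ form a closed loop on which $\nabla h_s\ge0$. By \eqref{eq:CR}, applied to $s$, we have $d\omega_s\ge0$ on this loop, and hence $d\omega_s=\nabla h_s=0$ on it. So the maximum spreads to all vertices, and $h_s$ is constant. Thus $u$ is a Doyle solution.

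Case (2): $h_t$ is nonconstant for every corner class $t$. By Proposition~\ref{prop:level}, $\phi=\pm1$ at each vertex of $\B$. Let $z,z'$ be adjacent vertices. Since $\B$ has at least six sides, $z$ and $-z'$ do not lie on a common side. So $\|z-z'\|<2$, and \eqref{eq:lip} gives $\phi(z)=\phi(z')$. Thus $\phi$ has the same value at all vertices of $\B$. Suppose this value is $1$, the other case being symmetric. On each side $[z,z']$ we have
$$
\phi\ge1-\tfrac12\|z-z'\|>0=\phi(0).
$$

For large $k$, every vertex $a$ that minimizes $\psi$ in $R_k\B$ therefore has all its neighbors in $R_k\B$. On the edges leaving $a$ we have $d\psi\ge0$, and so $\nabla u\ge0$. The sum of $\nabla u$ over these edges telescopes to zero. So $\nabla u$ and $d\psi$ vanish on them, and the neighbors of $a$ are minimizers too. This is impossible, as the set of minimizers is finite and $\G^*$ is infinite and connected. So Case (2) does not occur.
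\end{proof}

\section{Existence of non-Doyle solutions}\label{sec:flex}
In this section, we prove the other half of Theorem~\ref{thm:net}.

\begin{theorem}\label{thm:flex}
If $\B=-\B$ is a parallelogram, then there is a solution that is not a Doyle solution.
\end{theorem}

Choose positively oriented linear coordinates with $\|(x,y)\|=|x|+|y|$. Let $t$ and $s$ be the corner classes on the positive $x$-axis and the positive $y$-axis. Our model for the conjugate function is $|x|-|y|$. In \S\ref{ss:var} we show that a sufficiently accurate approximate solution can be corrected. We construct its pieces in \S\ref{ss:per} and \S\ref{ss:axes}, and we glue them in \S\ref{ss:glue}.

\subsection{A variational criterion}\label{ss:var}
For $j\in[-\lambda(\bar e),\lambda(e)]$ and $\zeta\in\R$, put
$$
g_e(j,\zeta)=\int_{F_e^{-1}(j)}^{\zeta}(F_e(\xi)-j)\,d\xi.
$$
The lower limit may be infinite, and the integral then still converges. This function is nonnegative and strictly convex in $\zeta$. If $j$ is not an endpoint of its interval, then $g_e(j,\zeta)$ grows linearly as $\zeta\to\pm\infty$. With $\delta=|F_e(\zeta)-j|$, we have
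\begin{equation}\label{eq:gap}
\kappa\,\delta^2\le g_e(j,\zeta)\le C(1+|\zeta|)\,\delta^{1/2}.
\end{equation}
The lower bound holds because $F_e'$ is bounded. For the upper bound, put $T=|\zeta|+\log^+(1/\delta)$. The integrand has absolute value at most $\delta$ for $|\xi|\le T$, and at most $C\exp(-|\xi|)$ for $|\xi|>T$.

\begin{prop}\label{prop:var}
Let $\psi^*$ be an admissible function with no bi-infinite tight path, and suppose that $u^*$ satisfies
\begin{equation}\label{eq:sum}
\sum_e(1+|\nabla u^*(e)|)\,\big|F_e(\nabla u^*(e))-d\psi^*(e)\big|^{1/2}<\infty.
\end{equation}
Then there is a solution whose conjugate $\psi$ satisfies $\sum_e|d\psi(e)-d\psi^*(e)|^2<\infty$.
\end{prop}
\begin{proof}
We first remove the tight edges. Let $e$ be tight. By K\"onig's lemma, one of the following two sets is finite: the vertices reachable from $e^+$ by tight paths, and the vertices from which $e^-$ is reachable by tight paths. Lower $\psi^*$ slightly on the first set, or raise it slightly on the second. This gives a finitely supported $\chi_e$ such that $\psi^*+\chi_e$ is admissible and not tight at $e$.

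Put $\psi'=\psi^*+\sum\epsilon_e\chi_e$, where the $\epsilon_e>0$ have sum less than $1$ and decrease sufficiently fast. Then $\psi'$ is admissible, has no tight edges, and satisfies \eqref{eq:sum} in place of $\psi^*$. Also $d\psi'-d\psi^*$ is square summable.

By \eqref{eq:gap}, the functional $E(u)=\sum_e g_e(d\psi'(e),\nabla u(e))$ is finite at $u^*$. Each term is nonnegative and proper in $\nabla u(e)$. So a minimizing sequence, normalized at one vertex, has a pointwise convergent subsequence. By Fatou's lemma its limit $u$ is a minimizer. Varying $u$ at a single vertex shows that $F(\nabla u)-d\psi'$ is closed. Hence $u$ is a solution. The square summability follows from the lower bound in \eqref{eq:gap}.
\end{proof}

\subsection{Periodic states}\label{ss:per}
Let $S$ be a vertex or a side of $\B$, and let $N$ be linear. Among the functions $u$ with $u-N$ periodic, minimize
\begin{equation}\label{eq:per}
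\sum_{e\ S\text{-free},\ e\bmod\Lambda}g_e(d\Psi_S(e),\nabla u(e)).
\end{equation}
This is a strictly convex proper function of the values of $\nabla u$ on free edges. So a minimizer exists, and these values are unique and depend continuously on $N$. Comparison with $u=N$ shows that they are $O(1+|N|)$. We may add a constant to $u$ on each class of vertices of $\G/\Lambda$ connected across free edges, and so we can arrange that
\begin{equation}\label{eq:corr}
|u-N|\le C(1+|N|).
\end{equation}

Define $J=F(\nabla u)$ on free edges and $J=d\Psi_S$ on the others. The Euler--Lagrange equation says that $J$ is closed. It is periodic, and it satisfies $J\le\lambda$ with equality exactly on $\M_S$. We call $(u,J)$ the \emph{state} of $(S,N)$.

We also need a function that jumps exactly across $\M_S$. Take a circulation $\gamma$ supported on $\M_S/\Lambda$, with weight at least $1$ on each edge there. Since $\gamma$ is balanced at each vertex, there is a function $V_S$ on the vertices of $\G$ with $\nabla V_S(e)=\gamma(e)-\gamma(\bar e)$. Thus $\nabla V_S\ge1$ on $\M_S$, and $\nabla V_S=0$ on $S$-free edges. Up to a periodic function, $V_S(z)$ is a positive multiple of $\det([\gamma],z)$.

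On each quadrant $Q$, the function $|x|-|y|$ agrees with $p_S$ for a side $S$ of $\B$. We write $\M_Q$ and $V_Q$ for $\M_S$ and $V_S$, and $(u_Q,J_Q)$ for the state of $(S,0)$. Fix $\psi_Q$ with $d\psi_Q=J_Q$. Since $J_Q=d\Psi_S$ on cycles of two independent classes, $\psi_Q-p_S$ is periodic.

Let $Q_\pm=\{x>0,\ \pm y>0\}$. Then $\psi_{Q_\pm}-(x\mp y)$ is periodic, and $\M_t\subseteq\M_{Q_\pm}$. For $c\in\R$, let $(u_c,J_c)$ be the state of $(t,cx)$. Let $q(c)$ be the sum of $J_c$ along a path from a vertex $a$ to $a+s$.

\begin{lem}\label{lem:state}
The function $q$ is continuous, and $|q(c)|<\|s\|$. For $\pm c\ge0$, we have $|J_c-J_{Q_\pm}|\le C\exp(-\kappa|c|)$.
\end{lem}
\begin{proof}
Continuity was noted above. By Lemma~\ref{lem:norm}, a minimal cycle of class $\pm s$ is not contained in $\M_t/\Lambda$. Summing $J_c\le\lambda$ along such cycles gives $|q(c)|<\|s\|$.

Let $Q=Q_\pm$. The difference $J_Q-d\Psi_t$ is closed and periodic, and it vanishes except on $t$-free edges. By summation by parts, replacing $d\Psi_t$ with $J_Q$ changes the functional \eqref{eq:per} for $(t,cx)$ by a constant. So $u_c$ also minimizes $\sum_{t\text{-free}}g_e(J_Q(e),\nabla u(e))$.

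The linear part of $V_t$ is a positive multiple of $y$. That of $V_Q$ is $Ay\pm Bx$ with $A,B>0$. So for a suitable constant $A'$, the function
$$
u'=u_Q+\frac{|c|}{B}\,(V_Q-A'V_t)
$$
has linear part $cx$. Its term in the functional vanishes at each edge that is free for $\M_Q$. On $\M_Q\setminus\M_t$ we have $J_Q=\lambda$ and $\nabla u'\ge|c|/B-C$, so the term is at most $C\exp(-\kappa|c|)$. The minimum is therefore at most $C\exp(-\kappa|c|)$. The lemma now follows from the lower bound in \eqref{eq:gap}.
\end{proof}

\subsection{States along the axes}\label{ss:axes}
Let $X$ be the positive $x$-axis, and put $\M_X=\M_t$. We interpolate between the states of $Q_-$ and $Q_+$ by letting $c$ increase with $y$. In the next lemma, $C_0$ is the constant of Lemma~\ref{lem:norm}(3). The other constants may depend on $\eta$ and $K$.

\begin{lem}\label{lem:axis}
For all $\eta,K>0$ there are a function $u_X$ and an admissible function $\psi_X$, with $J_X=d\psi_X$, such that the following hold.
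\begin{enumerate}
\item $J_X$ is invariant under $t$, and its set of tight edges is $\M_X$.
\item $|\psi_X-\psi_{Q_\pm}|\le C\exp(-\kappa e^{\kappa|y|})$ for $\pm y\ge0$.
\item $\psi_X\le\psi_{Q_\pm}+C_0$ everywhere.
\item If $\psi_X(a)>\psi_{Q_\pm}(a)-K$, then $\pm y(a)>K$, and $|J_X-J_{Q_\pm}|\le\eta$ on all edges at $a$.
\item $|u_X|\le Ce^{C(|x|+|y|)}$. When $x$ and $|y|$ are large, $u_X$ has the sign of $xy$, and $|u_X|\asymp xe^{\mu|y|}$ for some $\mu>0$.
\item When $x$ is large, $(1+|\nabla u_X|)\,|F(\nabla u_X)-J_X|^{1/2}\le C\exp(-\kappa xe^{\kappa|y|})$.
\end{enumerate}
\end{lem}
\begin{proof}
For $m\ge1$ and $\tau\in\R$, define
$$
c(v)=\sinh\frac{V_t(v)-\tau}{m},\qquad u_X(v)=u_{c(v)}(v),\qquad J_X(e)=J_{c(e^L)}(e).
$$
The function $c$ is invariant under $t$, and it has the same value on the two sides of a $t$-free edge. On the other edges $J_c$ does not depend on $c$. So $J_X(\bar e)=-J_X(e)$, and $J_X$ agrees with $J_{c(v)}$ around the face of $\G^*$ containing $v$. Hence $J_X$ is closed. Let $\psi_X$ be a primitive. This gives (1).

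We have $1+|c|\asymp e^{\mu|y|}$ for some $\mu>0$, so (5) follows from \eqref{eq:corr}. On free edges, $F(\nabla u_X)=J_X$. On $\M_t$ we have $\nabla V_t\ge1$, and so
$$
c(e^L)-c(e^R)\ge\kappa\big(1+|c(e^L)|+|c(e^R)|\big).
$$
By \eqref{eq:corr}, it follows that $\nabla u_X\ge\kappa xe^{\mu|y|}$ on $\M_t$ when $x$ is large. This gives (6).

It remains to choose $m$, $\tau$ and the additive constant in $\psi_X$. The functions $D_\pm=\psi_X-\psi_{Q_\pm}$ are invariant under $t$. By Lemma~\ref{lem:state}, $D_\pm$ converges to a constant $A_\pm$ as $y\to\pm\infty$, at the rate stated in (2). The convergence is locally uniform in $\tau$, so $A_+-A_-$ is continuous in $\tau$. Increasing $\tau$ by the $s$-period of $V_t$ translates $J_X$ by $s$, and this increases $A_+-A_-$ by $2\|s\|$. So for every $m$ we can choose $\tau$ and the additive constant with $A_+=A_-=0$. This gives (2).

Since $\psi_X$ is admissible, Lemma~\ref{lem:norm}(3) gives
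\begin{equation}\label{eq:mono}
D_\pm(a)\le D_\pm(a\pm ns)+C_0\qquad\text{for all }n\ge0.
\end{equation}
Letting $n\to\infty$ gives (3).

For (4), choose $c_*>0$ so that $|J_c-J_{Q_\pm}|\le\eta$ whenever $\pm c\ge c_*$. In the region where $|c|\le3c_*$, we have
$$
D_\pm(a\pm s)-D_\pm(a)=\|s\|\pm q(c)+o(1)\qquad\text{as }m\to\infty,
$$
uniformly in $a$ and $\tau$. For large $m$, Lemma~\ref{lem:state} bounds this below by a positive constant that does not depend on $m$.

Suppose that $c<c_*$ on some face at $a$. Then the sequence $a+ns$, $n\ge0$, spends at least $\kappa m$ consecutive steps in the region $2c_*\le c\le3c_*$. Using \eqref{eq:mono} before and after these steps, we get $D_+(a)\le2C_0-\kappa m$, with $\kappa$ independent of $m$. In the same way, $D_-(a)\le2C_0-\kappa m$ if $c>-c_*$ on some face at $a$.

Now let $m$ be large, and suppose that $D_+(a)>-K$. Then $c\ge c_*$ on all faces at $a$, so $|J_X-J_{Q_+}|\le\eta$ on the edges at $a$. Moreover,
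$$
2y(a)=D_+(a)-D_-(a)+O(1)\ge\kappa m-K-O(1)>2K.
$$
The case of $Q_-$ is symmetric.
\end{proof}

The same construction applies to the other three half-axes. For the negative $x$-axis, we rotate the coordinates by $\pi$. For a half $Y$ of the $y$-axis, we replace $F_e(\zeta)$ with $-F_e(-\zeta)$ and $(u,\psi)$ with $(-u,-\psi)$, and we rotate the coordinates by $\pm\pi/2$. This reverses minimal cycles, and it preserves the norm and the model $|x|-|y|$.

We obtain $u_Y$, $\psi_Y$, $J_Y$ and $\M_Y$ with the properties in Lemma~\ref{lem:axis}, where the roles of $x$ and $y$ are exchanged. The inequality in (3) becomes $\psi_Y\ge\psi_Q-C_0$, and the hypothesis of (4) becomes $\psi_Y(a)<\psi_Q(a)+K$. In (5), the function $u_Y$ again has the sign of $xy$. If a quadrant $Q$ is bounded by the half-axes $X$ and $Y$, then $\M_X\cup\M_Y\subseteq\M_Q$.

\subsection{Gluing}\label{ss:glue}
\begin{proof}[Proof of Theorem~\ref{thm:flex}]
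We assign a quadrant to each vertex of $\G^*$. In the sector $|y|\le x$, a vertex is assigned $Q_+$ if its component in $\M_t$ lies in $\{y>0\}$, and $Q_-$ otherwise. Here a vertex not on $\M_t$ is its own component. We proceed in the same way around the other three half-axes, and we break ties arbitrarily. By Lemma~\ref{lem:norm}(2), a vertex far from both axes is assigned the quadrant that contains it.

Choose $\eta$ so that $2\eta<\lambda(e)-J_Q(e)$ whenever $e\notin\M_Q$. Choose $K>C_0+1$ so large that a vertex with $|x|,|y|>K$ and all its neighbors are assigned the quadrant that contains it. Apply Lemma~\ref{lem:axis} to the four half-axes. If $a$ is assigned the quadrant $Q$, bounded by the horizontal half-axis $X$ and the vertical half-axis $Y$, put
$$
\chi(a)=\psi_X(a)+\psi_Y(a)-\psi_Q(a).
$$
By Lemma~\ref{lem:axis}(2), $\chi=|x|-|y|+O(1)$.

\emph{Step 1: $\chi$ is admissible near infinity.}
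Suppose that both ends of $e$ are assigned $Q$, and that
\begin{equation}\label{eq:close}
|J_X(e)-J_Q(e)|\le\eta,\qquad|J_Y(e)-J_Q(e)|\le\eta.
\end{equation}
If $e\notin\M_Q$, then $d\chi(e)<\lambda(e)$ by the choice of $\eta$. If $e\in\M_Q$, then
$$
d\chi(e)=J_X(e)+J_Y(e)-\lambda(e)\le\lambda(e),
$$
with equality only if $e\in\M_X\cap\M_Y$.

The edges not covered by this argument lie within a bounded distance of the axes. Along a horizontal half-axis $X$, the difference $d\chi-J_X$ tends to zero on these edges. Since $J_X$ is invariant under $t$, it follows that $d\chi(e)<\lambda(e)$ for all sufficiently distant such $e\notin\M_X$. For a distant $e\in\M_X$, both ends are assigned the same quadrant $Q$, and $d\chi(e)=J_Y(e)\le\lambda(e)$. The vertical half-axes are treated in the same way.

So, with finitely many exceptions, $d\chi(e)\le\lambda(e)$, and equality implies that both ends of $e$ are assigned the same quadrant and that $e\in\M_X\cap\M_Y$. The components of $\M_X\cap\M_Y$ are bounded, by Lemma~\ref{lem:norm}(2). Hence $\chi$ has no infinite tight path.

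\emph{Step 2: correcting $\chi$ on a finite set.}
Let $Z$ be the finite set of endpoints of edges with $d\chi>\lambda$. We claim that
\begin{equation}\label{eq:order}
\max_X\psi_X(z)<\min_Y\psi_Y(z)-1\qquad\text{for all }z\in Z,
\end{equation}
where $X$ ranges over the horizontal half-axes and $Y$ over the vertical ones. Suppose that $\psi_X(z)\ge\psi_Y(z)-1$, and let $Q$ be the quadrant bounded by $X$ and $Y$. By Lemma~\ref{lem:axis}(3),
$$
\psi_X(z)>\psi_Q(z)-K,\qquad\psi_Y(z)<\psi_Q(z)+K.
$$
By Lemma~\ref{lem:axis}(4), $z$ and its neighbors are assigned $Q$, and \eqref{eq:close} holds on all edges at $z$. So $z\notin Z$, which proves the claim.

Fix $z\in Z$, and let $b$ tend to infinity. If $|y(b)|\to\infty$, then $\chi(b)-\dist(z,b)\to-\infty$. If $y(b)$ stays bounded, then
$$
\chi(b)=\psi_X(b)+o(1)\le\psi_X(z)+\dist(z,b)+o(1)
$$
for the nearby half-axis $X$. There are symmetric lower bounds involving the vertical half-axes. So there is an $R$ such that, for all $z\in Z$ and all $a,b\notin R\B$,
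$$
\chi(b)-\dist(z,b)\le\max_X\psi_X(z)+\tfrac12,\qquad
\chi(a)+\dist(a,z)\ge\min_Y\psi_Y(z)-\tfrac12.
$$
It follows that $\chi(b)-\chi(a)\le\dist(a,b)$ for all $a,b\notin R\B$. Indeed, if a geodesic from $a$ to $b$ avoids $Z$, we sum $d\chi\le\lambda$ along it. If it passes through a point of $Z$, we use \eqref{eq:order}. Therefore
$$
\psi^*(b)=\inf_{a\notin R\B}\big(\chi(a)+\dist(a,b)\big)
$$
is finite and admissible, and it equals $\chi$ outside $R\B$. By Step 1, it has no bi-infinite tight path.

\emph{Step 3: the function $u^*$.}
By Lemma~\ref{lem:axis}(5), there is a small $\rho>0$ with the following property. Far from the origin, we have $|u_X|<|u_Y|$ near the lines $|y|=\rho|x|$, and $|u_Y|<|u_X|$ near the lines $|x|=\rho|y|$. Put $u^*=u_X$ where $|y|\le\rho|x|$, and $u^*=u_Y$ where $|x|\le\rho|y|$. In the four remaining sectors, put $u^*=\min\{u_X,u_Y\}$ if $xy>0$, and $u^*=\max\{u_X,u_Y\}$ if $xy<0$. Then $u^*$ grows at most exponentially.

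We check \eqref{eq:sum}. Call a function of $z\in\R^2$ \emph{negligible} if it is $O(\exp(-\kappa e^{\kappa\|z\|}))$. In the sector around a horizontal half-axis $X$, and near the boundary of this sector, we have $u^*=u_X$ far from the origin. There $d\psi^*-J_X$ is negligible, by Lemma~\ref{lem:axis}(2) for the vertical half-axes. So these edges contribute a finite sum, by Lemma~\ref{lem:axis}(6). The same holds around the vertical half-axes.

In the remaining sector of a quadrant $Q$, both $|x|$ and $|y|$ are comparable to $\|z\|$. So $F(\nabla u_X)$, $F(\nabla u_Y)$ and $d\psi^*$ all differ negligibly from $J_Q$. On each edge there, $\nabla u^*$ lies between $\nabla u_X$ and $\nabla u_Y$. Hence $F(\nabla u^*)-d\psi^*$ is negligible. This proves \eqref{eq:sum}.

Proposition~\ref{prop:var} now gives a solution whose conjugate satisfies $d\psi-J_Q\to0$ along the diagonal of each quadrant $Q$. The four periodic functions $J_Q$ are distinct, so $d\psi$ is not periodic. Thus this solution is not a Doyle solution.
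\end{proof}

Theorems~\ref{thm:rigid} and \ref{thm:flex} together prove Theorem~\ref{thm:net}.

\end{document}
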